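\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumptions}[thm]{Assumptions}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{thm}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\BU}{{\mathbb U}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\fa}{{\mathfrak a}}
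\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fsl}{{\mathfrak{sl}}}
\newcommand{\Sl}{{\rm Sl}}
\newcommand{\Gl}{{\rm Gl}}
\newcommand{\End}{{\rm End}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\inj}{{\rm inj}}
\newcommand{\sys}{{\rm sys}}
\newcommand{\area}{{\rm area}}
\begin{document}
\title[A gap below the Arakelov bound]{A gap below the Arakelov bound
for families of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $Y$ be a smooth complex projective curve of genus $q$, let $S\subset Y$ be finite, and let $f:\sA\to U=Y\setminus S$ be a non-isotrivial family of $g$-dimensional polarized abelian varieties with unipotent local monodromies. The logarithmic Higgs bundle of $R^1f_*\C$ is the sum of a unitary part and of a part
$$\theta:F^{1,0}\longrightarrow F^{0,1}\otimes\Omega^1_Y(\log S)$$
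with $F^{1,0}$ ample. Put
$$g_0={\rm rank}(F^{1,0}),\qquad \chi=\deg\Omega^1_Y(\log S),\qquad
\delta=g_0\cdot\chi-2\deg(F^{1,0}).$$
The Arakelov inequality of Faltings and Deligne (\cite{Fa}, \cite{De2}) states that $\delta\geq 0$. Viehweg and Zuo \cite{VZ} proved that $\delta=0$ forces $U$ to be a Shimura curve and $f$ to be a Kuga family, up to \'etale coverings. We show that the equality can be replaced by an inequality.

Ramified coverings have to be allowed in the conclusion, since a slightly ramified base change of a family with $\delta=0$ has a small defect $\delta$. So we call $f$ \emph{of Shimura type} if over some finite \'etale covering of $U$ it is the pullback of a family over a curve which reaches the Arakelov bound.

\begin{theorem}\label{main}
For each $g$ there is a constant $c=c(g)>0$ such that for all families $f$ which are not of Shimura type the following holds.
\begin{enumerate}
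\item[a.] One has
$$2\deg(F^{1,0})\leq\Big(g_0-\frac{c}{(q+1)^{12/13}}\Big)\cdot\deg\Omega^1_Y(\log S).$$
\item[b.] If $q\leq c\cdot\chi$, for example if $Y=\BP^1$, then
$$2\deg(F^{1,0})\leq (g_0-c)\cdot\deg\Omega^1_Y(\log S).$$
\end{enumerate}
\end{theorem}

No assumption is made on the polarization, on the unitary part or on rigidity. Since $\delta<g_0\chi$, the lower bound for $\delta$ has the optimal order of growth in b), and in a) for each fixed $q$. We do not know whether the inequality in b) holds without any condition on $q$. The exponent $12/13$ comes from the method, and we have not computed $c$. As $q+1\leq 2\chi$, one obtains a bound in which $q$ does not occur.

\begin{corollary}\label{power}
If $f$ is not of Shimura type, then $\delta\geq \frac{c}{2}\chi^{1/13}$. In particular, for given $g$ and $\delta$ such families exist only for finitely many pairs $(q,\#S)$.
\end{corollary}

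Let us spell out the case of two elliptic curves. If a non-constant rational function $u$ on $Y$ takes the values $0,1,\infty$ only in $S$, then $\deg(u)\leq\chi$ by the inequality of Mason and Stothers. Two functions can come close to this bound simultaneously only for a modular reason.

\begin{corollary}\label{abc}
There is an absolute constant $c>0$ with the following property. If $u$ and $v$ are non-constant rational functions on $Y$, taking the values $0,1,\infty$ only in $S$, then either
$$\deg(u)+\deg(v)\leq\big(2-c\,(q+1)^{-12/13}\big)\cdot(2q-2+\#S),$$
or the Legendre curves with parameters $u$ and $v$ are isogenous over $\overline{\C(Y)}$.
\end{corollary}

The theorem of Viehweg and Zuo has been completed and extended in several directions. M\"oller \cite{Moe} proved its converse, and Moonen \cite{Mo} gave the precise classification of the Shimura curves in the moduli space of abelian varieties. The Arakelov equality for one direct factor characterizes Kobayashi geodesics \cite{MV}, and bases of higher dimension are treated in \cite{MVZ} and \cite{CGT}. All these characterizations require an exact equality. Lu and Zuo \cite{LZ} obtained strict inequalities for families of Jacobians from the geometry of fibred surfaces. Liu, Zhang and Zhang \cite{LZZ} write the defect as a ramification term plus a curvature integral, and they show that the latter vanishes precisely if the period map has values in a diagonal disc. For general families not of Shimura type we know of no earlier lower bound for $\delta$ which grows with $\chi$.

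The proof makes essential use of the $\Z$-structure. In Section \ref{sechiggs} we show that at most points of $U$ the period map agrees with a geodesic disc up to an error of about $(\delta/\chi)^2$. In Section \ref{secwalk} we study subgroups of $\pi_1(U)$ which confine a random walk for a long time. Sections \ref{secorder} and \ref{seclattice} show that the monodromy of such a subgroup can be made smaller, until it is the one of a Shimura curve. So most of $U$ is extremely close to Shimura curves of controlled height. Those curves are well separated (Section \ref{secdiscs}), and in Section \ref{secproof} the negativity of their normal bundles forces $U$ to map to one of them.

Several ideas are borrowed. The shape of the argument resembles the effective closing lemmas of homogeneous dynamics (see \cite{LM}). The use of orders of vanishing is modelled on the determinant method \cite{BP}, and the count in Step 2 of Section \ref{secorder} is an instance of an inequality of Heier and Levin \cite{HL}. The functions on lattices in Section \ref{seclattice} are variants of those of Eskin, Margulis and Mozes \cite{EMM}; for their relation to stability see \cite{dS}.

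\section{Almost maximal Higgs fields}\label{sechiggs}

From now on $c$ and $C$ denote positive constants which may change from line to line. They depend only on $g$, as do the bounds implicit in $\ll$, $\asymp$, $O(\ )$ and in the word ``bounded''.

Write $U=\Gamma\backslash\sH$, with the metric of curvature $-1$, so $\area(U)=2\pi\chi$. We denote by $B(y,r)$ the closed balls in $\sH$, and by $\inj(y)$ the injectivity radius of $U$ at the image of $y$. The thin part of $U$ consists of $O(\chi)$ cusps and collars, and $\area\{\inj<r\}\ll r\chi$. The group $\Sl_2(\R)$ acts from the right on the unit tangent vectors $\hat y$ of $\sH$.

Let $\rho:\Gamma\to\Gl(V_\Z)$ be the monodromy representation and $G$ the identity component of its Zariski closure. By \cite{De1} and \cite{De2} the Lie algebra $\fg$ of $G$ is semisimple and a subvariation of Hodge structures of $\End(V_\Q)$. The period map $\varphi:\sH\to\sX$ has values in a $G(\R)^0$-orbit, the symmetric space of $G$. Write $V_\R=\V\oplus\BU$, with $\BU$ the unitary part. The variation $\fg$ is polarized by $Q(X,X')=-{\rm tr}(XX')$, which is integral on $\fg_\Z=\fg\cap\End(V_\Z)$. Up to isomorphism there are only finitely many possibilities for $\fg_\R$ with $Q$ and its Hodge structure. Hodge norms at $z\in\sX$ or at $\varphi(y)$ are written $\|\ \|_z$ or $\|\ \|_y$.

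Given $\hat y$, identify $\sH$ with the unit disc, centered at $\hat y$, and the Siegel space of $\V$ with the symmetric $g_0\times g_0$ matrices of operator norm less than $1$, centered at $\varphi(y)$. By the Schwarz lemma we may arrange that
$$\varphi(z)=z\cdot\phi(z),\qquad\|\phi(z)\|\leq1,\qquad
\phi(0)={\rm diag}(\sigma_1,\ldots,\sigma_{g_0}),\quad 0\leq\sigma_i\leq 1.$$
In particular $\varphi$ and the logarithms of Hodge norms of flat vectors have bounded Lipschitz constants. The $\sigma_i$ are the singular values of the Higgs field $\xi\in\fg^{-1,1}$ in the direction $\hat y$. Put
$$b(y)=\sum_i(1-\sigma_i^2),\qquad u(y)=-\sum_i\log\sigma_i^2\geq b(y).$$
The Chern form of $F^{1,0}$ is $\frac{1}{4\pi}\sum\sigma_i^2$ times the area form, hence
\begin{equation}\label{defect}
\int_U b=2\pi\delta .
\end{equation}
If $\delta<\chi$, then $\det\theta\neq0$, and $\det\theta$ has exactly $\delta$ zeros on $Y$.

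Let $z\in\sX$, and let $e\in\fg^{-1,1}$ induce an isometry $\V^{1,0}\to\V^{0,1}$ at $z$. The triple $e$, $e^*$, $[e^*,e]$ defines a homomorphism $\iota:\fsl_2(\R)\to\fg_\R$, under which $\V$ is a sum of two-dimensional representations and $\BU$ is trivial. We also write $\iota$ for the homomorphism of groups. We call $\iota$, its image $\fs$, and the totally geodesic disc $D_\fs=\iota(\Sl_2(\R))\cdot z$ \emph{standard}. The circle $\iota({\rm SO}_2)$ induces the Hodge decomposition of $\fg$ at $z$. So $\iota$ determines $z$, and the centralizer of $\iota$ is compact.

If $b(y)\leq 1/2$, then $e=\xi(\xi^*\xi)^{-1/2}$, extended by zero outside of $\V^{1,0}$, lies in every subalgebra containing $\xi$ and $\xi^*$, because
$$[[\xi,\xi^*],\xi(\xi^*\xi)^k]=2\xi(\xi^*\xi)^{k+1}.$$
We denote the corresponding standard homomorphism by $\iota(\xi)$ or $\iota_{\hat y}$.

\begin{lemma}\label{harnack}
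Let $\hat y'=\hat y s$, with $y'$ at bounded distance from $y$. Then $b(y')\ll b(y)$, and for $b(y)$ small
\begin{equation}\label{transport}
\iota_{\hat y'}=\Ad(\iota_{\hat y}(s))\circ\iota_{\hat y}+O(b(y)).
\end{equation}
If $b(y)=0$, then $\varphi(\sH)$ is a standard disc.
\end{lemma}
\begin{proof}
For a unit vector $v$ the holomorphic function $\langle(1-\phi(z))v,v\rangle$ has non-negative real part, and its value at $0$ lies in $[0,b(y)]$. So its absolute value is at most $b(y)(1+|z|)/(1-|z|)$. Hence $\varphi(z)-z\cdot 1$ and its derivative are $O(b(y))$ on compact sets. For the map $z\mapsto z\cdot1$ one has $b=0$, and (\ref{transport}) holds without error term. Both $b$ and $\iota$ depend smoothly on the $1$-jet of the map.
\end{proof}

\begin{lemma}\label{type}
If $\varphi(\sH)$ lies in a standard disc $D_\fs$, then $f$ is of Shimura type.
\end{lemma}
\begin{proof}
Since $\varphi$ is not constant, $\rho(\Gamma)$ preserves $D_\fs$. So $\fs$ is an ideal of $\fg_\R$, its complement is compact, and $\sX=D_\fs$. The elements of $G(\R)^0\cap\Gl(V_\Z)$ which are trivial modulo $3$ form a lattice $\Gamma_0$, by the theorem of Borel and Harish-Chandra. The curve $\Gamma_0\backslash\sX$ carries a family with unipotent local monodromies and with $b=0$, hence with $\delta=0$. A subgroup of finite index of $\Gamma$ maps to $\Gamma_0$, and $\varphi$ induces the required morphism, which is algebraic by Picard's theorem.
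\end{proof}

The next estimate is stronger than (\ref{defect}), and it is the reason for the square in $(\delta/\chi)^2$. The gradient bound in its proof is a matrix version of the Schwarz--Pick lemma for derivatives \cite{Be}.

\begin{proposition}\label{lp}
For each fixed $p$ with $1/2<p<1$ one has $\int_U b^p\ll\delta$.
\end{proposition}
\begin{proof}
We may assume that $0<\delta<\chi$. Then $u>0$ by \ref{harnack}. In the coordinates above
$$u(z)=-\log|\det\varphi'(z)|^2-2g_0\log(1-|z|^2)+2\log\det(1-\varphi(z)\overline{\varphi(z)}).$$
Evaluating at $0$, and using $|\phi_{ii}'(0)|\leq1-\sigma_i^2$ and $\sigma_i\geq e^{-u/2}$, one finds outside the zeros of $\det\theta$
\begin{equation}\label{laplace}
\Delta u=2b,\qquad|\nabla u|\leq 2b\,e^{u/2}.
\end{equation}
Therefore
$$\Delta(u^p)\geq 2p\,u^{p-1}b\,\big(1-2(1-p)e^u\big)\gg b^p$$
as long as $u$ is at most a small constant $u_0$. Let $\psi$ be smooth on $(0,\infty)$, equal to $u^p$ for $u\leq u_0$, and constant for $u\geq2u_0$. Then $\psi(u)$ is smooth on $U$ with bounded gradient and Laplacian, so $\int_U\Delta\psi(u)=0$. On $\{u\geq u_0\}$ one has $b\gg1$, and by (\ref{defect}) this set has area $O(\delta)$. The claim follows.
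\end{proof}

For $w\in\bigwedge^j\fg_\R$ let $w^-$ be the induced holomorphic section of $(\bigwedge^j\fg_\C)/F^0$. Since $w$ is real,
\begin{equation}\label{norms}
Q(w,w)=\|w\|^2+O(\|w^-\|^2).
\end{equation}

\begin{lemma}\label{curvature}
After rescaling the Hodge metric on the components of $(\bigwedge^j\fg_\C)/F^0$ by suitable constants, the following holds unless $w^-$ vanishes identically on $\sH$. One has $\Delta\log\|w^-\|\geq-C$ on $\sH$, and $\Delta\log\|w^-\|\geq1/2$ where $b<c$.
\end{lemma}
\begin{proof}
The bundle is the pullback of a homogeneous bundle on $\sX$, so its curvature is a continuous function of $\xi$. It suffices to bound it on a standard disc. There the graded piece of type $(-p,p)$ is a sum of copies of the $p$-th power of the tangent bundle, with $p\geq 1$, and local generators of this power satisfy $\Delta\log\|\cdot\|=p$. Rescaling makes the contribution of the second fundamental forms of the Hodge filtration as small as we wish.
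\end{proof}

In the sequel $\|w^-\|$ refers to this metric.

\section{Random walks and subgroups of the fundamental group}\label{secwalk}

Let $\ell\geq2$ be a large constant. By \emph{the walk} from $x\in\sH$ we mean the Markov chain $x=y_0,y_1,\ldots$, with $y_{i+1}$ uniformly distributed in $B(y_i,\ell)$. One can write $\hat y_{i+1}=\hat y_is$, for a random $s\in\Sl_2(\R)$ whose law is invariant under ${\rm SO}_2$ on both sides. On each quotient of $\sH$ the walk is reversible with respect to the area. Expectations are denoted by $\E$.

Consider a Euclidean representation of $\Sl_2(\R)$, compatible with transposition, and with weights at most $K$ (the weights of $\R^2$ being $\pm1$). Write $w=w_0+w_1$, where $w_0$ is the projection to the invariants, and put
$$|w|=\max(\|w_0\|,\|w_1\|).$$

\begin{lemma}\label{growth}
If $a>0$, $aK<2$, and if $\ell$ is large, then $\E\,|s^{-1}w|^{-a}\leq|w|^{-a}$ for all $w\neq 0$.
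\end{lemma}
\begin{proof}
Since $w_0$ is fixed, it suffices to treat $w=w_1$ of norm $1$. Some projection of $w$ to an irreducible factor has norm $\gg1$. It is a binary form of degree $k$, with $1\leq k\leq K$. Factoring it, one finds unit vectors $l_i\in\C^2$ with $\|s^{-1}w\|\gg\prod_{i=1}^k\|s^{-1}l_i\|$. Passing to real or imaginary parts we may take the $l_i$ to be real. By H\"older's inequality it remains to note that for $0<ak<2$
$$\lim_{t\to\infty}\int_0^{2\pi}(e^t\cos^2\alpha+e^{-t}\sin^2\alpha)^{-ak/2}\,d\alpha=0.\qedhere$$
\end{proof}

This will be applied to finitely many representations and exponents, depending only on $g$, and we fix $\ell$ accordingly. Up to the end of the proof of \ref{criterion} we work with a parameter $N$, larger than a constant depending on $g$, and we put $L=\log N$.

\begin{assumptions}\label{ass}\
\begin{enumerate}
\item[a.] The polarization is principal, $\rho$ is trivial modulo $3$, and $\BU$ is either zero or not defined over $\Q$.
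\item[b.] $\delta\leq N^{-12/13}\chi$.
\item[c.] $U$ is divided into pieces of area $O(N)$, such that one step of the walk from a uniformly distributed point leaves its piece with probability $O(N^{-1/2})$.
\end{enumerate}
\end{assumptions}

The reader may think of $N=\chi$ and of one piece. By a) the group $\rho(\Gamma)$ is neat (\cite{Bo}, \S17), so each of its subgroups has a connected Zariski closure. Put
$$\zeta=10^{-5},\qquad\eta=N^{-24/13+\zeta}.$$
A point $y$ is \emph{good} if $b(y)\leq\eta$ and $\inj(y)\geq N^{-\zeta}$. An event, or a subset of $U$, is \emph{rare} if its probability, or its relative area, is at most $N^{-c}$. By \ref{lp}, for $p$ close to $1/2$, the points which are not good form a rare set.

\begin{definition}\label{trap}
A \emph{trap} $(\Gamma',\Omega)$ consists of a subgroup $\Gamma'\subset\Gamma$ and a $\Gamma'$-invariant measurable set $\Omega\subset\sH$ of good points with $\area(\Gamma'\backslash\Omega)\ll N$. It \emph{holds $x$ for $n$ steps} with probability $p$ if the walk from $x$ satisfies $y_0,\ldots,y_n\in\Omega$ with probability at least $p$. We say that $\Gamma'$ \emph{confines} $x$, with exponent $c\leq 1$, if some trap $(\Gamma',\Omega)$ holds $x$ for $N^c$ steps with probability greater than $1-N^{-c}$.
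\end{definition}

The last condition is open on the set of good points. By \ref{ass}, c), and by the invariance of the area, $\Gamma$ confines all points outside a rare set.

\begin{lemma}\label{martingale}
Let $(\Gamma',\Omega)$ be a trap, $x\in\Omega$ and $n\leq N$. Let $\Psi>0$ be a $\Gamma'$-invariant measurable function on $\Omega$, extended by zero. Assume that $\Psi(y')\asymp\Psi(y)$ for $y,y'\in\Omega$ at distance at most $\ell$, and that the mean of $\Psi$ on $B(y,\ell)$ is at most $(1+1/n)\Psi(y)$ for $y\in\Omega$. For the walk from $x$ let $T$ be the largest $i\leq n$ with $y_0,\ldots,y_i\in\Omega$, and put $X_i=\log\Psi(y_{i+1})-\log\Psi(y_i)$ for $i<T$.
\begin{enumerate}
\item[a.] The probability that $\Psi(y_i)<\Psi(x)/r$ for some $i\leq T$ is $O(nN^{1+\zeta}/r)$, for all $r\geq 1$.
\item[b.] $\E\log(\Psi(x)/\Psi(y_T))\leq CL$ and $\E\sum_{i<T}X_i^2\leq CL$.
\end{enumerate}
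\end{lemma}
\begin{proof}
The law of $y_1$ on $\Gamma'\backslash\sH$ has density $O(N^\zeta)$, as $x$ is good. Reversing the path $y_1,\ldots,y_i$, the probability in a), for a given $i$, is at most $O(N^\zeta)$ times the integral over $y\in\Gamma'\backslash\Omega$ of the probability that the walk from $y$ stays in $\Omega$ for $i-1$ steps and multiplies $\Psi$ by at least $cr$. By Markov's inequality the latter is $O(1/r)$. This proves a), and the first part of b) follows.

Given $y_0,\ldots,y_i\in\Omega$, the expectation of $(e^{X_i}-1)\cdot 1_{i<T}$ is at most $1/n$ plus the probability that $y_{i+1}\notin\Omega$. So $\E\sum_{i<T}(e^{X_i}-1)\leq2$. The $X_i$ are bounded, hence $X_i^2\ll e^{X_i}-1-X_i$, and the second part of b) follows from the first.
\end{proof}

The next lemma replaces Deligne's theorem of the fixed part.

\begin{lemma}\label{fixed}
Assume that $(\Gamma',\Omega)$ holds $x$ for $n\leq N$ steps with probability $1/2$, and that $\rho(\Gamma')$ fixes $w\in\bigwedge^j\fg_\R$ up to sign. Then
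$$\|w^-\|_y\leq N^Ce^{-cn}\|w\|_x\qquad\mbox{for all }y\in B(x,1).$$
\end{lemma}
\begin{proof}
Let $\|w\|_x=1$, and form $|w|_y$ with the action $\iota_{\hat y}$ and the Hodge norm. By (\ref{transport}), for good points $y$, $y'$ at distance at most $\ell$,
$$|w|_{y'}=(1+O(\eta))\,|\iota_{\hat y}(s)^{-1}w|_y .$$
By \ref{growth} the function $\Psi(y)=|w|_y^{-a}$, with $a=1/(2\dim\fg)$, satisfies the assumptions of \ref{martingale}. Hence $\E\log\|w\|_{y_T}\leq CL$.

We may assume that $v=\log\|w^-\|$ is not identically $-\infty$. By \ref{harnack} and \ref{curvature} a step from a good point increases the expectation of $v$ by at least $c$. The stopping time $\min(T+1,n)$ has mean at least $n/2$, and we obtain $\E\,v(y_1)\leq CL-cn$. On $B(x,\ell)$ the function $v$ is subharmonic and at most $C$. The mean value inequality gives the claim.
\end{proof}

\begin{proposition}\label{structure}
There is an integer $n_0\asymp L$ with the following property. If $(\Gamma',\Omega)$ holds $x$ for $n_0$ steps with probability $1/2$, then the Zariski closure $H'$ of $\rho(\Gamma')$ is reductive. If $\fh$ denotes the derived algebra of its Lie algebra, there is a standard homomorphism $\iota':\fsl_2(\R)\to\fh_\R$ with $\iota'=\iota_{\hat x}+O(\eta)$.
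\end{proposition}
\begin{proof}
Taking $n_0/L$ large, the factor in \ref{fixed} becomes smaller than any prescribed power of $1/N$.

The Lie algebra of the unipotent radical of $H'$ is defined over $\Q$, so $\rho(\Gamma')$ fixes its Pl\"ucker vector $w$ up to sign. If this algebra were not zero, we would have $Q(w,w)=0$, contradicting \ref{fixed} and (\ref{norms}).

Choose a Cartan subalgebra $\fa$ of the centralizer of $\fh_\R$ in $\fg_\R$ which contains the Lie algebra of the center of $H'$. Then $\fl=\fh_\R\oplus\fa$ is its own normalizer, and $\rho(\Gamma')$ fixes its Pl\"ucker vector $w$. By \ref{fixed} and (\ref{norms}) we can normalize $Q(w,w)=1$, and then $\|w\|_x\leq2$. There are only finitely many conjugacy classes of such subalgebras \cite{Ri}. Each of them is stable under some Cartan involution, so $w$ is a minimal vector for the corresponding norm, and $G(\R)^0w$ is closed \cite{RS}.

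Apply the \L ojasiewicz inequality (\cite{BCR}, 2.6.7) to the function $\|w'^-\|_x$ on the compact semialgebraic set of all $w'\in G(\R)^0w$ with $\|w'\|_x\leq2$. It bounds the distance to the zero set by a fixed positive power of the function. For $n_0/L$ large we find $\epsilon\in G(\R)^0$, at distance $O(N^{-2})$ from $1$, such that $\epsilon w$ is of type $(0,0)$ at $x$. So $\fl'=\Ad(\epsilon)\fl$ is a Hodge substructure.

By Cauchy's estimate the derivative of $w^-$ at $x$ is $O(N^{-2})$. As $w$ is of type $(0,0)$ up to $O(N^{-2})$, this derivative is $\pm\xi w+O(N^{-2})$. Hence $\xi\cdot\epsilon w=O(N^{-2})$. The annihilator of $\epsilon w$ in $\fg_\C$ is $\fl'_\C$, and by compactness $\xi$ is at distance $O(N^{-2})$ from some $\xi'\in\fl'^{-1,1}$. The image of $\iota(\xi')$ lies in $\fl'$, hence in its derived algebra. Take $\iota'=\Ad(\epsilon^{-1})\circ\iota(\xi')$.
\end{proof}

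We call $\fh$, or $\Gamma'$, \emph{minimal} if $\fh_\R$ is the direct sum of a standard $\fsl_2(\R)$ and of a compact ideal.

\section{Orders of vanishing of matrix coefficients}\label{secorder}

Let $\fh\subset\fg$ be a semisimple $\Q$-subalgebra, and let $\iota:\fsl_2(\R)\to\fh_\R$ be standard. Let $H$ be the adjoint group of $\fh$, let $M\subset H(\R)$ be the centralizer of $\iota$, which is compact, and put $H_0=\iota(\Sl_2(\R))\cdot M$.

For a representation $R$ of $H$ let $K(R)$ be the largest weight of $\iota$ on $R$, and let $\sE\subset\End(R)$ be the linear span of $H$. Define $\sE_0$ as the span of $H_0$, and $\sE_{j+1}=\sE_j+\fh\cdot\sE_j$. Put
$$o(R)=\frac{1}{\dim\sE}\sum_{j\geq1}j\cdot\dim(\sE_j/\sE_{j-1}).$$
The dual of $\sE$ is the space of matrix coefficients of $R$, and the annihilator of $\sE_j$ consists of those vanishing along $H_0$ to an order greater than $j$. So $o(R)$ is at least the average order of vanishing of any basis of this space.

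\begin{proposition}\label{order}
If $\fh$ is not minimal, there is a representation $R$ of $H$ over $\Q$, of bounded dimension, with $o(R)\geq0.271\cdot K(R)>0$.
\end{proposition}
\begin{proof}
The constant is chosen to be smaller than $19/70$.

\medskip\noindent{\bf Step 1.} Reduction to three cases.

As its centralizer is compact, $\iota$ has a non-zero component exactly in the non-compact simple ideals of $\fh_\R$. These are absolutely simple, since the Cartan involution is inner. On each of them $\iota$ has weights $0,\pm2$, and on each of their non-trivial constituents in $V_\C$ it has weights $\pm1$. Over $\C$, and apart from $\fsl_2$, this leaves the following possibilities (see \cite{Sat}).
\begin{enumerate}
\item[i.] $\mathfrak{sp}_{2n}$ or $\fsl_{2n}$ with $n\geq2$, or $\mathfrak{so}_{4n}$ with $n\geq3$. The defining representation is $\C^2\otimes\C^d$, with $\iota$ acting on the first factor.
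\item[ii.] $\mathfrak{so}_n$ with $n\geq7$, where $\iota$ is the inclusion of $\mathfrak{so}_3$.
\end{enumerate}
For $\mathfrak{so}_8$ we have used triality. For $\mathfrak{so}_{4n}$ with $n\geq 3$, the non-trivial constituents in $V_\C$ are defining representations in case i) and half spin representations in case ii). So all non-compact ideals of one $\Q$-simple factor of $\fh$ belong to the same case.

We will take $R_\C$ to be a multiple of a tensor product $\bigotimes R_v$ over a Galois stable set of simple factors of $H_\C$. The representation $R_v$ will be the same for all these factors, and its class will be invariant under all automorphisms. A bounded multiple of the product is then defined over $\Q$, and multiplicities do not affect $\sE$. One has $K(R)=\sum K(R_v)$ and $o(R)\geq\sum o(R_v)$, both sums taken over the non-compact factors. If i) or ii) occurs, we use only the corresponding $\Q$-simple factor, and it suffices to treat one $R_v$.

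\medskip\noindent{\bf Step 2.} Case i).

Take $R_v=\End(\C^{2d})^{\otimes k}$, so $K=2k$. Let $\bar H$ be the closure of the set of pairs $([X],[X^{-1}])$, for $X$ in the classical group, in the Segre embedding of $\BP(M_{2d})\times\BP(M_{2d})$. The matrix coefficients are the restrictions to $\bar H$ of forms of degree $k$.

On $H_0$ the pair $(X,X')$ has the form $(\gamma\otimes A,\ {\rm adj}(\gamma)\otimes A')$, where ${\rm adj}$ is the adjugate of a $2\times2$ matrix. Moreover $AA'=A'A$ is a scalar, and in the symplectic and orthogonal cases $A'$ is proportional to the adjoint $A^\dagger$ for the bilinear form on $\C^d$. These conditions are given by linear equations on $X\otimes X'$. In fact, the first one says that this tensor becomes symmetric in the two factors $M_2$ after applying ${\rm adj}$ to the second one, and the others are then linear in $A\otimes A'$. Let $Z\subset\bar H$ be the zero set of these equations.

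We claim that $\dim Z\leq 3+d_0$, where $d_0$ is the dimension of the centralizer of $\iota$, that is of ${\rm PGl}_d$ or of the isometry group of $\C^d$. The factor $[\gamma]$ contributes $3$, and the pairs $([A],[A'])$ with $AA'\neq0$ contribute $d_0$. Consider the pairs with $AA'=A'A=0$ and ${\rm rank}(A)=r$. In the linear case they depend on $r(2d-r)+(d-r)^2-2=d^2-2$ parameters. In the other cases $A$ is given by two isotropic $r$-planes and by an isomorphism of $r$-dimensional spaces. The number of these parameters is $d_0$ minus the dimension of the isometry group of $\C^{d-2r}$. This proves the claim.

Put $h=\dim\bar H$ and $e=h-3-d_0$. Choose linear forms $l_0,\ldots,l_h$ without a common zero on $\bar H$, such that $e$ of them vanish on $Z$. The homogeneous coordinate ring of $\bar H$ is finite over $\C[l_0,\ldots,l_h]$, and it contains a graded free submodule of full rank. The monomials of degree $k$ have average degree $ke/(h+1)$ in the $e$ distinguished variables. Hence
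$$\liminf_{k\to\infty}\frac{o(R_v)}{K(R_v)}\geq\frac{e}{2(h+1)}.$$
For the three series the right hand side is
$$\frac{3(n^2+n-2)}{4(2n^2+n+1)}\geq\frac3{11},\qquad
\frac{3(n^2-1)}{8n^2}\geq\frac9{32},\qquad
\frac{3(2n^2-n-1)}{2(8n^2-2n+1)}\geq\frac{21}{67},$$
and these numbers exceed $19/70$.

\medskip\noindent{\bf Step 3.} Case ii).

Take $R_v=\bigwedge^j\C^n$, with $j$ the largest even integer less than $n/2$. It is irreducible, and $K=2$. The group $H_0$ preserves the four summands $\bigwedge^i\C^3\otimes\bigwedge^{j-i}\C^{n-3}$. If $p_0,\ldots,p_3$ are their relative dimensions, then $o(R_v)\geq1-\sum p_i^2$.

For $n=7$ and $n=8$ one finds $\sum p_i^2=189/441$ and $334/784$. For $n\geq9$
$$p:=p_1+p_2=\frac{3j(n-j)}{n(n-1)}\in\Big[\frac12,\frac{27}{32}\Big],\qquad
\frac{p_1}{p}=\frac{n-j-1}{n-2}\in\Big[\frac12,\frac7{10}\Big],$$
so $\sum p_i^2\leq0.58p^2+(1-p)^2$. In all cases $\sum p_i^2<0.44$, and $o(R_v)>0.28\cdot K$.

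\medskip\noindent{\bf Step 4.} All $r\geq2$ non-compact ideals are isomorphic to $\fsl_2(\R)$.

Take $R_v=(\C^2)^{\otimes k}$, with $k$ even, for all factors of type $A_1$. Then $K(R)=rk$. The matrix coefficients of the product over the non-compact factors form the space $(S^k\C^4)^{\otimes r}$ of polynomials in a $4\times r$ matrix, and $H_0$ maps to the matrices of rank one. For a partition $\lambda$, the $\Gl_4$-isotypical part of type $\lambda$ lies in the span of products of minors, whose sizes are the lengths of the columns of $\lambda$. So it vanishes along the matrices of rank one to order at least $rk-\lambda_1$.

For $r=2$ the partitions are $(k+j,k-j)$, with $0\leq j\leq k$. Each occurs once, with dimension
$$\tfrac1{12}(2j+1)(k+j+2)(k+j+3)(k-j+1)(k-j+2).$$
So the average of $j/k$ tends to
$$\int_0^1x^2(1-x^2)^2dx\Big/\int_0^1x(1-x^2)^2dx=\frac{16}{35},$$
and $\liminf o(R)/K(R)\geq19/70$.

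For $r\geq3$ we use the Casimir operator of $\mathfrak{gl}_4$. On the type $\lambda$ it acts by $\sum\lambda_i^2+O(k)$, and its normalized trace on $(S^k\C^4)^{\otimes r}$ is $k^2(r+r(r-1)/4)+O(k)$. So the average of $\lambda_1$ is at most $rk/\sqrt2+O(1)$, and $1-1/\sqrt2>19/70$.

Only finitely many types occur for given $g$, so $k$ can be taken bounded.
\end{proof}

\section{Unstable lattices}\label{seclattice}

\begin{proposition}\label{minimal}
Each point outside a rare set is confined by a minimal subgroup of $\Gamma$, with an exponent depending only on $g$.
\end{proposition}
\begin{proof}
Assume that $\Gamma'$ confines $x$. Let $n\approx N^{c}$, for a sufficiently small $c$ depending on $g$ and on the exponent of confinement, and choose $i$ uniformly in $[0,n/2]$, independently of the walk from $x$. We will show:
\begin{enumerate}
\item[$(*)$] Outside a rare event, $y_i$ is confined by $\Gamma'$ if $\Gamma'$ is minimal, and otherwise by a subgroup whose monodromy has a Zariski closure of smaller dimension.
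\end{enumerate}
If $x$ is uniformly distributed on $U$, so is $y_i$. Starting with $\Gamma$ and applying $(*)$ at most $\dim G$ times, one obtains the proposition.

To see that $y_i$ is confined it suffices to find a trap, determined by $x$ and $y_i$, which outside a rare event contains $y_i,\ldots,y_{i+n'}$, for $n'\approx n^{1/3}$. This follows from the Markov property and from Markov's inequality. In particular $(*)$ holds for $\Gamma'$ minimal, and we assume that $\Gamma'$ is not minimal.

\medskip\noindent{\bf Step 1.} A family of norms.

Let $(\Gamma',\Omega)$ be the given trap, and let $\fh$ be as in \ref{structure}. Remove from $\Omega$ the points which it does not hold for $n_0$ steps with probability $1/2$. By the strong Markov property this at most doubles the probability of escape within $n$ steps. By \ref{structure} we can now choose for each $\hat y$ over $\Omega$ a standard $\iota'_{\hat y}=\iota_{\hat y}+O(\eta)$ with values in $\fh_\R$. We do so measurably, and compatibly with $\Gamma'$ and with rotations of $\hat y$. Then (\ref{transport}) holds for $\iota'$, with error $O(\eta)$.

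Apply Section \ref{secorder} to $\iota=\iota'_{\hat x}$. Homomorphisms from $\fsl_2$ are infinitesimally rigid, so two of them at distance $O(\eta)$ are conjugate by an element at distance $O(\eta)$ from $1$. Hence as long as the walk stays in $\Omega$ one has $\iota'_{\hat y}=\Ad(h_{\hat y})\circ\iota$, for some $h_{\hat y}\in H(\R)$, unique modulo $M$. We discard all other points of $\Omega$. For a step inside $\Omega$
\begin{equation}\label{cocycle}
h_{\hat ys}\in h_{\hat y}\cdot\iota(s)\cdot\exp(X)\cdot M,\qquad X\in\fh_\R,\quad\|X\|_x\ll\eta.
\end{equation}

Let $R$ be given by \ref{order}, and $K=K(R)$. Choose a Euclidean norm on $R_\R$ adapted to the Cartan involution defined by $\iota$, and use the Hilbert--Schmidt norm on $\sE_\R$. The ring $\sE_\Z$ generated by the image of $\Gamma'$ is a lattice in $\sE$, since this image is Zariski dense in $H$ and lies in an arithmetic subgroup. The trace form is integral and non-degenerate on $\sE_\Z$, and $\sE_\R$ is stable under transposition. So the covolume of $\sE_\Z$ is at least $1$.

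Let $v=\sum v_j$ be the orthogonal splitting of the filtration $\sE_j$. It is preserved by $H_0$. With $\eta'=N^\zeta\eta$ we define
$$\|v\|_*^2=\sum_j\eta'^{-2j}\|v_j\|^2,\qquad\|v\|_{*,y}=\|h_{\hat y}^{-1}v\|_* .$$
The operator $X$ in (\ref{cocycle}) maps $\sE_j$ to $\sE_{j+1}$, so its norm for $\|\ \|_*$ is $O(N^{-\zeta})$. Call $\log(\mbox{covolume})/\mbox{rank}$ the slope of a lattice. For the new norms $\sE_\Z$ has slope at least $0.271\cdot K\log(1/\eta')$, whereas $\|1\|_{*,x}\ll1$.

Among the quotients of $\sE_\Z$ by proper primitive $H$-invariant sublattices let $\Lambda$ be one of maximal slope $\mu$, for the quotient norms, and let $m$ be its rank. As $H$ is semisimple, the slopes of invariant sublattices and of their quotients do not depend on $y$. All non-zero invariant sublattices of $\Lambda$ have slope at least $\mu$. The image of $1$ in $\Lambda$ is not zero, since $1$ generates $\sE$. For $a=(2-\zeta)/K$ one has
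\begin{equation}\label{margin}
a\mu\geq(2-\zeta)\cdot0.271\cdot\big(\tfrac{24}{13}-2\zeta\big)L\geq1.0005\cdot L.
\end{equation}
This inequality determines the exponent in \ref{main}.

For a primitive sublattice $W\subset\Lambda$ of rank $j$ let $|W|_y$ be the modified norm of Section \ref{secwalk} of its Pl\"ucker vector, formed with $\|\ \|_{*,y}$ and $\iota'_{\hat y}$. It equals the covolume up to a factor at most $\sqrt2$, and exactly if $W$ is invariant. By (\ref{cocycle}), for a step inside $\Omega$,
\begin{equation}\label{step}
|W|_{y'}=(1+O(N^{-\zeta}))\,|\iota'_{\hat y}(s)^{-1}W|_y.
\end{equation}
The weights on $\bigwedge^j\Lambda_\R$ are at most $jK$, so \ref{growth} applies with the exponent $a/j$.

\medskip\noindent{\bf Step 2.} The lattice remains unstable.

Define $P_0$ by $a(2m+1)mP_0=\zeta L$. For $P\in\{P_0,2P_0,\ldots,(2m+1)P_0\}$ and $1\leq j\leq m$ put
$$\kappa_{P,j}(y)=\mu-\frac1j\log\min_{{\rm rank}\,W=j}|W|_y-P(m-j),$$
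$$\kappa_P=\max_j\kappa_{P,j},\qquad\Psi_P=\sum_j e^{a\kappa_{P,j}}.$$
Call $j$ \emph{isolated} at $y$ if the minimal $|W|_y$ in rank $j$ is smaller than all others by a large constant factor. We choose this factor such that $W$ is still the only minimizer after one step inside $\Omega$.

If $j$ is not isolated, there are two sublattices $W\neq W'$ which attain the minimum up to a constant factor. Their intersection and their sum have ranks $j-k$ and $j+k$, with $k\geq1$, and the product of their covolumes is at most the one for $W$ and $W'$. So
$$(j-k)\kappa_{P,j-k}+(j+k)\kappa_{P,j+k}\geq2j\kappa_{P,j}+2Pk^2-C,$$
where the first term is omitted for $k=j$. Hence
\begin{equation}\label{isolated}
\kappa_{P,j}(y)\leq\kappa_P(y)-P/m+C\qquad\mbox{if $j$ is not isolated at $y$.}
\end{equation}
Using (\ref{step}) and \ref{growth} for the isolated $j$, and (\ref{isolated}) for the others, the mean of $\Psi_P$ on $B(y,\ell)$ is at most
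$$\big(1+O(N^{-\zeta})+O(e^{-aP_0/m})\big)\Psi_P(y).$$
So \ref{martingale} applies if $n$ is a sufficiently small power of $N$. We also take $n\leq N^\zeta$.

The image of $1$ and (\ref{margin}) give $\log\Psi_P(x)\geq(1.0005-\zeta)L-C$. By \ref{martingale}, a), with $r=N^{1+3\zeta}$, outside a rare event the walk stays in $\Omega$ for $n$ steps, and all $\kappa_P$ remain positive along it.

\medskip\noindent{\bf Step 3.} One destabilizing sublattice persists.

By \ref{martingale}, b), by the Cauchy--Schwarz inequality and by the random choice of $i$,
$$\E\Big(\sum_{i\leq k<\min(i+n',T)}|X_k|\Big)^2\ll Ln'^2/n\ll Ln^{-1/3}.$$
So outside a rare event each $\kappa_P$ varies by $O(1)$ along $y_i,\ldots,y_{i+n'}$.

As a function of a real variable $P$, the number $\kappa_P(y_i)$ is the maximum of $m$ linear functions. So on one of the $m$ intervals $[P-P_0,P+P_0]$, with $P=2P_0,4P_0,\ldots,2mP_0$, it is given by a single index $j$. Fix this $P$ and $j$. If $\kappa_P=\kappa_{P,j'}$ at one of the points $y_i,\ldots,y_{i+n'}$, comparison with the values for $P\pm P_0$ gives $|j'-j|P_0\ll1$, hence $j'=j$. By (\ref{isolated}) the index $j$ is isolated at all these points. So they all have the same unique minimizer $W$ of rank $j$, and $W$ is determined by $y_i$.

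Let $\Gamma''\subset\Gamma'$ be the stabilizer of $W$, and let $\Omega''\subset\Omega$ be the set of points at which $W$ is the only minimizer of rank $j$. Then $\Gamma''\backslash\Omega''$ injects into $\Gamma'\backslash\Omega$, so $(\Gamma'',\Omega'')$ is a trap containing $y_i,\ldots,y_{i+n'}$. Since $\kappa_{P,j}(y_i)>0$, the sublattice $W$ is not invariant under $H$. Hence $\rho(\Gamma'')$ is not Zariski dense in the connected group $H'$, and $(*)$ follows.
\end{proof}

\section{Shimura discs}\label{secdiscs}

A positive number is called \emph{moderate} if it is at most $N^C$. We will use without further comment that linear algebra in bounded dimension preserves moderate heights, and Minkowski's theorem: a lattice has a basis of moderate length if its covolume and the inverse of its minimal length are moderate.

For a standard disc $D=D_\fs$ let $w_D\in\bigwedge^3\fg_\R$ be a Pl\"ucker vector of $\fs$ with $Q(w_D,w_D)=1$. The normalizer of $\fs$ is the sum of $\fs$ and of a compact algebra. So the zero set of $w_D^-$ on $\sX$ is $D$, and the derivative of $w_D^-$ is injective on the normal directions. By (\ref{norms}), and since the orbit of $w_D$ is closed,
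\begin{equation}\label{distance}
\|w_D^-\|_z\asymp{\rm dist}(z,D)\qquad\mbox{if one of the two sides is bounded.}
\end{equation}
For a subalgebra $\fh\subset\fg$ write $\fh_\Z=\fh\cap\fg_\Z$.

\begin{proposition}\label{close}
There is a set $\sG\subset U$ of good points, with rare complement, such that for each $x$ over $\sG$ there is a minimal $\Q$-subalgebra $\fh$, with disc $D$, satisfying:
\begin{enumerate}
\item[a.] $\|w_D^-\|\leq\exp(-N^c)$ on $B(x,1)$.
\item[b.] $\fh_\Z$ has a basis of moderate length at $x$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $(\Gamma',\Omega)$ be the trap given by \ref{minimal}, and let $\fs$ be the non-compact ideal of its algebra. Then a) follows from \ref{fixed} and (\ref{norms}).

Let $\Gamma_1$ be generated by the elements of $\Gamma'$ which move $x$ by at most $2\ell n_0$, and put $\Omega_1=\Gamma_1\cdot(\Omega\cap B(x,\ell n_0))$. Then $\Gamma_1\backslash\Omega_1$ injects into $\Gamma'\backslash\Omega$, and $(\Gamma_1,\Omega_1)$ holds $x$ for $n_0$ steps with probability $1/2$. By \ref{structure} the Zariski closure of $\rho(\Gamma_1)$ is reductive, and the Lie algebra $\fh$ of its derived group $H_1$ is not compact. So $\fh_\R$ contains $\fs$, and $\fh$ is minimal.

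The generators of $\rho(\Gamma_1)$ have moderate norm at $x$. All Zariski closures of subgroups being connected, chains of such closures have bounded length. Hence boundedly many generators suffice for Zariski density, and boundedly many conjugates of their commutators, by words of bounded length, generate a dense subgroup of $H_1$. Consider words in the latter elements. The algebra $\sB\subset\End(V_\Q)$ spanned by $H_1$ is semisimple, and it has a basis consisting of words of bounded length. Using the trace form one sees that all words of bounded length have coordinates of moderate height in this basis.

There are only finitely many conjugacy classes of connected semisimple subgroups of $\Gl_{2g}(\C)$, so the ideal of $H_1\subset\sB$ is generated in bounded degree. A polynomial of bounded degree lies in this ideal if it vanishes on all words up to some bounded length. So the tangent space $\fh$ of $H_1$ at $1$ is spanned by integral combinations of the basis with moderate coefficients. This implies b).
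\end{proof}

The discriminant of $Q$ on $\fh_\Z$ in \ref{close} is at most $N^{A_0}$ in absolute value, for a constant $A_0$. We call the disc of any minimal $\Q$-subalgebra satisfying this bound a \emph{Shimura disc}. The group $\Gamma$ permutes the Shimura discs. At each point of such a disc $\fh_\R$ is stable under the Cartan involution, so $\fh_\Z$ has moderate covolume there. Let $\sys(z)$ be the minimal length of a non-zero vector of $\fg_\Z$ at $z$.

\begin{lemma}\label{cusp}
There is a constant $A_1$ such that for each point $z$ of a Shimura disc $D$, and for $\lambda_0=N^{-A_1}$, one has:
\begin{enumerate}
\item[a.] If $\fh_\Z$ has a basis of length at most $r$ at $z$, then $\sys(z)\geq(2+r)^{-C}$. Moreover $\sys\circ\varphi\geq N\lambda_0$ on $\sG$.
\item[b.] If $\sys(z)\leq N\lambda_0$, then $\BU=0$, and in the Siegel coordinates for some symplectic basis of $V_\Z$
$$D=\{\tau_0+\omega E;\ {\rm Im}\,\omega>0\}.$$
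Here $\tau_0$ and $E$ are rational symmetric matrices of moderate height, and $E$ is positive definite. At $z$ the numbers ${\rm Im}\,\omega$ and $1/\sys(z)$ agree up to a moderate factor. The exponents implicit here do not depend on $A_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply to a non-zero $v\in\fg_\Z$ all products of at most $\dim\fg$ basis vectors of $\fh_\Z$. The resulting integral vectors span an $\fh$-submodule. It is stable under the Weil operator at $z$, so it is not isotropic, and one of these vectors has length at least $1$. This proves the first claim of a), and the second one follows from \ref{close} for $A_1$ large. If $\BU=0$, the same argument applies to $V_\Z$.

In b), by a) and by Minkowski's theorem, $\fh_\Z$ contains a primitive vector $e$ with $\|e\|_z<1$. An integral matrix of norm less than $1$ is nilpotent. So $e$ lies in $\fs$, and the ideal $\fs$ generated by $e$ is defined over $\Q$. Then $\BU=V_\R^\fs$ is defined over $\Q$, hence zero.

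Move from $z$ along the geodesic of $D$ leading away from the fixed point of $e$, up to the point $z_0$ with $\|e\|_{z_0}=1$. A nilpotent $e'\in\fh_\Z$ which is not a multiple of $e$ satisfies $|Q(e,e')|\geq1$. So $\fh_\Z$ has no non-zero vector shorter than $1$ at $z_0$, and it has a basis of moderate length there. By the argument for a), the same holds for the unimodular lattice $V_\Z$. We can therefore choose a symplectic basis of moderate length, adapted to the Lagrangian $\ker(e)$. In this basis $\fs$ and $e$ have moderate height, and $e$ generates the translations by real multiples of a definite matrix $E$. The kernel of a second nilpotent element of $\fs$ of moderate height gives $\tau_0$.

At $z_0$ both ${\rm Im}\,\omega$ and its inverse are moderate. If $d$ is the hyperbolic distance from $z_0$ to $z$, then on the way ${\rm Im}\,\omega$ is multiplied by $\exp(d)$, the length of $e$ by $\exp(-d)$, and no vector of $\fg$ shrinks faster. This proves the last claim.
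\end{proof}

Fix a smooth radial averaging kernel on $\sH$, supported in radius $1$. Let $\log\lambda$ be its convolution with $\log\min(\sys\circ\varphi,\lambda_0)$. Then $\lambda\asymp\min(\sys\circ\varphi,\lambda_0)$, the Laplacian of $\log\lambda$ is bounded, and $\lambda=\lambda_0$ near $\sG$. For a Shimura disc $D$ put
$$v_D=\log(\|w_D^-\|/\lambda),\qquad\bar v_D(y)=\max_{B(y,1)}v_D.$$
We say that $D$ is \emph{near} $y$ if $\bar v_D(y)\leq-A_2L$, for a large constant $A_2$. Let $\vartheta(y)$ be the diameter of $\varphi(B(y,1))$, and $\vartheta_0=\lambda_0N^{-3}$.

\begin{proposition}\label{separation}
The number of Shimura discs near $y$ is moderate. It is at most one if $\vartheta(y)\geq\vartheta_0$ or if $\sys(\varphi(y))<\lambda_0$.
\end{proposition}
\begin{proof}
Assume first that $\sys(\varphi(y))\geq\lambda_0$. For a disc near $y$ the lattice $\fh_\Z$ has a basis of moderate length at $y$. The number of such vectors in $\fg_\Z$ is moderate, hence so is the number of discs.

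Let $D$ and $D'$ be two of them. In a reduced basis of $\fh_\Z+\fh'_\Z$ both algebras have moderate height, their structure constants are moderate, and the coordinate norm agrees with the Hodge norm up to a moderate factor. The ideal $\fs$ is a common eigenspace of the endomorphisms of $\fh$ commuting with ${\rm ad}(\fh)$. So $\fs$ and $\fs'$ are defined over a number field of bounded degree, and they have moderate height. By Liouville's inequality they are equal, or their distance is at least $N^{-C}$, with $C$ independent of $A_2$.

If $\vartheta(y)\geq\vartheta_0$, there are two points at distance at least $\vartheta_0$ which by (\ref{distance}) are both within $O(N^{-A_2})$ of $D$ and of $D'$. The discs being totally geodesic, they have unit tangent vectors at distance $O(N^{-A_2}/\vartheta_0)$. Such a vector and its image under the complex structure generate $\fs$. For $A_2$ large we get $\fs=\fs'$.

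Assume now that $\sys(\varphi(y))<\lambda_0$, and apply \ref{cusp}, b), to $D$ and $D'$. The two Lagrangians coincide, since for $A_1$ large each is spanned by the vectors of $V_\Z$ of length less than $1$ at $y$. In both bases of this Lagrangian the Hodge metric is a multiple of the standard one up to moderate factors. So the coordinates differ by $\tau\mapsto P\tau P^t+P'$, with $P\in\Gl_g(\Z)$ of moderate height and $P'$ integral. Hence in the coordinates for $D$ one has $D'=\{\tau_0'+\omega'E'\}$, where $E'$ has moderate height and $\tau_0'$ has a moderate denominator.

Near $\varphi(y)$ the invariant metric is the Euclidean one multiplied by $\lambda(y)$, up to moderate factors. So $D$ and $D'$ contain points at Euclidean distance at most $N^{C-A_2}$. For $A_2$ large, the imaginary parts show that $E'\in\Q E$, and then the real parts show that $\tau_0'-\tau_0\in\Q E$. Thus $D=D'$.
\end{proof}

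High in a cusp the function $\lambda$ can be arbitrarily small, and the Schwarz lemma gives no useful upper bound for $v_D$. We use theta constants instead.

\begin{proposition}\label{upper}
There is a $\Gamma$-invariant $2$-Lipschitz function $t\geq L$ on $\sH$, such that the mean of $e^t$ on $U$ is moderate, and such that $v_D\leq C\,t(y)$ on $B(y,10)$ whenever $D$ is near $y$.
\end{proposition}
\begin{proof}
Fix a sufficiently large moderate even integer $k$. The theta constants with characteristics in $\frac1k\Z^{2g}$ have a common power, with moderate exponent, which makes them Siegel modular forms of moderate weight and level. These powers are permuted by ${\rm Sp}_{2g}(\Z)$ up to roots of unity (\cite{Ig}, Chapter V). Omit those which vanish on $\varphi(\sH)$. Consider all Laurent monomials $\Theta$ of total degree zero in at most $g^2+1$ of them, with exponents up to a sufficiently large moderate bound. Their number is moderate, and each one is a rational function of degree at most $N^C\chi$ on a finite covering of $Y$.

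Let $\nu$ be the sum of the pullbacks to $\sH$ of the Fubini--Study measure under all $\Theta$. It is $\Gamma$-invariant, and its mass on $U$ is at most $N^C\chi$. So
$$t(y)=L+\log\Big(1+\int_\sH e^{-2\,{\rm dist}(y,y')}d\nu(y')\Big)$$
is $2$-Lipschitz, and $e^t$ has a moderate mean.

Let $D$ be near $y$. Then $\|w_D\|$ is bounded on $B(y,10)$, and for $\sys(\varphi(y))\geq\lambda_0$ we are done. Otherwise use the coordinates $\tau$ of \ref{cusp}, b). On $B(y,20)$ the ratios of the eigenvalues of ${\rm Im}\,\tau$ are moderate, and for $A_1$ large all eigenvalues exceed $N$. Write $\tau[\alpha]=\alpha^t\tau\alpha$, and let $\alpha$ be zero, a basis vector of $\Z^g$, or a sum of two different basis vectors. For $k$ large the term $\beta=0$ dominates in the theta series:
$$\sum_{\beta\in\Z^g}\exp\big(\pi i\,\tau[\beta+\alpha/k]\big)
=\exp\big(\pi i\,\tau[\alpha]/k^2\big)\cdot\big(1+O(e^{-N})\big).$$
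The line $\C E$ is cut out by integral linear forms $l$ of moderate height, and $2l(\tau)$ is an integral combination of the $\tau[\alpha]$. So for each $l$ there is a monomial $\Theta$ without zeros and poles on $B(y,20)$, and with
$$\log\Theta=i\,r\,l(\tau)+O(1),$$
where $r>0$ and $1/r$ are moderate.

On $D$ the form $l$ is real. As $D$ is near $y$, for $A_2$ large one has $|\Theta|\asymp1$ on $B(y,1)$. Apply Jensen's formula to $\log(1+|\Theta|^2)$, and average over centers in $B(y,1)$. One finds that the mean of $\log^+|\Theta|$ on $B(y,15)$ is $O(1+\nu(B(y,20)))$. By the Borel--Carath\'eodory inequality the oscillation of $\log\Theta$ on $B(y,10)$ is $O(e^{t(y)})$. So on this ball the Euclidean distance from $\tau$ to $\tau_0+\C E$ is at most $N^Ce^{t(y)}$, and ${\rm dist}(\varphi,D)\leq N^Ce^{t(y)}\lambda$. Now use (\ref{distance}).
\end{proof}

\section{The proof of Theorem \ref{main} and of Corollary \ref{abc}}\label{secproof}

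\begin{proposition}\label{criterion}
There are constants $N_0$ and $A\geq1$ with the following property. Assume \ref{ass} for some $N\geq N_0$, and assume that either $\chi\ll N$ or $\delta\leq N^{-A}\chi$. Then $\varphi(\sH)$ lies in a standard disc.
\end{proposition}
\begin{proof}
Assume the contrary. Then no $v_D$ is identically $-\infty$. By \ref{curvature} one has $\Delta v_D\geq-C$ everywhere, and $\Delta v_D\geq1/2$ near $\sG$. We will glue the $v_D$ to one function on $U$, and integrate its Laplacian.

\medskip\noindent{\bf Step 1.} The regions belonging to the discs.

If $D$ is near $y$, then by \ref{upper} the function $Ct(y)-v_D$ becomes positive and superharmonic on $B(y,10)$ after adding a bounded smooth function. By the weak Harnack inequality, the $L^1$ norms of such a function and of its gradient on $B(y,6)$ are bounded by a constant times its infimum on $B(y,1)$. Its infima on any two unit balls in $B(y,6)$ are comparable. So for a large constant $A_3$ we obtain:
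\begin{enumerate}
\item[i.] If $\bar v_D(y)\leq-A_3t(y)$, then $D$ is near all points of $B(y,4)$.
\item[ii.] If $\bar v_D(y)=-A_3t(y)$, then $\int_{B(y,4)}(|v_D|+|\nabla v_D|)\ll t(y)$.
\end{enumerate}
Let $\Omega_D$ be the union of those components of the open set $\{\bar v_D<-A_3t\}$ which contain a good point. Let $n(y)$ be the number of Shimura discs with ${\rm dist}(y,\Omega_D)\leq2$. By i) and \ref{separation} this number is moderate. If $n(y)>1$, then $\sys(\varphi(y))\geq\lambda_0$ and $\vartheta(y)<\vartheta_0$, in particular $b(y)\geq1/2$.

Removing a rare set from $\sG$, we may assume that $t\ll L$ on $\sG$. For $y$ over $\sG$ and for the disc $D$ in \ref{close}, the same Harnack inequality gives $B(y,3)\subset\Omega_D$. Moreover $n(y)=1$.

\medskip\noindent{\bf Step 2.} If $\chi\ll N$ and $n(y)>1$, then $n(y)\ll\delta L$.

Put $z=\varphi(y)$. Each element $\gamma\neq1$ of $\rho(\Gamma)$ moves $z$ by a distance $d\gg\lambda_0$. In fact, if $d$ is small, the singular values of $\gamma$ are $1+O(d)$, and they come in reciprocal pairs. By Kronecker's theorem and by neatness $\gamma$ is unipotent. Then $\|\gamma-1\|_z^2=\|\gamma\|_z^2-2g\ll d^2$, and a bounded multiple of $\log\gamma$ is a non-zero vector of $\fg_\Z$ of length $O(d)$.

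So for some $r\asymp\lambda_0$ the translates under $\rho(\Gamma)$ of the ball of radius $10r$ around $z$ are disjoint. Let $\varphi(y')$ be within $r$ of $z$. If $\inj(y')\leq cr$, the shortest loop at $y'$ has trivial monodromy. Then $\varphi$ is invariant under an isometry which moves each point of $B(y',1)$ by a non-zero distance $O(\inj(y'))$. The second derivatives of $\varphi$ being bounded, this gives $\vartheta(y')\ll\inj(y')$. In any case, for such $y'$,
\begin{equation}\label{thin}
\vartheta(y')\leq\vartheta_0\qquad\mbox{implies}\qquad\vartheta(y')\ll\min(\vartheta_0,\inj(y')).
\end{equation}

For each disc counted in $n(y)$ join $y$ to a good point by a path within distance $2$ of $\Omega_D$. Let $y_D$ be its first point with $\vartheta=\vartheta_0$. Up to $y_D$ the image of the path stays within $r$ of $z$. Otherwise the function ${\rm dist}(\varphi,\rho(\Gamma)z)$ on $U$ would take all values in $[0,r]$ on an initial segment satisfying (\ref{thin}). Cover the image of this segment in $U$ by unit balls around a maximal $1$-separated subset. It has $O(\chi)$ points in the thick part, and in each thin component the sum of $\min(\vartheta_0,\inj)$ over its points is $O(\vartheta_0L)$. We would get $r\ll\chi\vartheta_0L$, which is false.

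Hence $\inj(y_D)\gg\vartheta_0$ by (\ref{thin}). The images of the $y_D$ in $U$ are $1$-separated. In fact, if $\gamma y_{D'}\in B(y_D,1)$, then $\rho(\gamma)$ moves $z$ by less than $3r$, so $\rho(\gamma)=1$ and $\gamma\Omega_{D'}=\Omega_{D'}$. By i) both discs are near $y_D$, and \ref{separation} gives $D=D'$.

One has $u(y_D)\geq b(y_D)\geq1/2$. By \ref{harnack} and (\ref{defect}) only $O(\delta)$ of the $y_D$ lie in the thick part. Each thin component contains $O(L)$ of them. Consider a thin component which contains some $y_D$, and on which $\det\theta$ has no zero, the puncture included. There $u$ is subharmonic by (\ref{laplace}), and by Schmid's norm estimates it is $O(\log|\log|z'||)$ in a local coordinate $z'$ at a puncture. By the maximum principle $u\geq1/2$, hence $b\gg1$, at some boundary point. So there are $O(\delta)$ such components, and at most $\delta$ others. This proves Step 2.

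\medskip\noindent{\bf Step 3.} Integration.

Let $\psi_D$ be the convolution of the characteristic function of $\Omega_D$ with our averaging kernel, and put
$$\Phi=\sum_D\psi_D\,v_D.$$
The sum is locally finite and $\Gamma$-invariant, and $\Phi\leq0$ by i). In
$$\Delta(\psi_Dv_D)=\psi_D\Delta v_D+2\nabla\psi_D\cdot\nabla v_D+v_D\Delta\psi_D$$
the last two terms vanish on $B(y,1)$ unless ${\rm dist}(y,\partial\Omega_D)\leq2$. In that case $y$ does not lie over $\sG$, and by ii) their $L^1$ norm on $B(y,1)$ is $O(t(y))$. Averaging over $y$, we find that $\Delta\Phi\geq h$ as distributions, for an integrable function $h$ on $U$ with
\begin{equation}\label{flux}
\int_Uh\geq\frac12\area(\sG)-C\int_{U\setminus\sG}n\cdot t.
\end{equation}
Since $n$ and the mean of $e^t$ are moderate, the set $\{t>CL\}$ contributes $O(\chi/N)$ to the last integral, for $C$ large. The set $\{n>1\}$ has area $O(\delta)$ by (\ref{defect}). Therefore
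$$\int_{U\setminus\sG}n\cdot t\ll N^{-c}L\chi+\delta L\cdot\max_{n>1} n.$$
If $\chi\ll N$, the last term is $O(\delta^2L^2)=O(N^{-11/13}L^2\chi)$, by Step 2 and \ref{ass}, b). If $\delta\leq N^{-A}\chi$ and $A$ is large, it is $O(\chi/N)$. In both cases (\ref{flux}) shows that $\int_Uh>0$ for $N\geq N_0$.

For $S=\emptyset$ this is absurd. Otherwise let $I(R)$ be the sum of the means of $\Phi$ on the circles of Euclidean radius $e^{-R}$ around the points of $S$. By Green's formula $2\pi I'(R)$ is at least the integral of $h$ outside these circles, for almost all large $R$. So $I(R)\to+\infty$, contradicting $\Phi\leq0$.
\end{proof}

\begin{lemma}\label{pieces}
If $q\leq\chi/N$, then $U$ satisfies \ref{ass}, c).
\end{lemma}
\begin{proof}
Consider the Voronoi cells in $U$ of a maximal $1$-separated subset of the thick part. Their number $k$ is $O(\chi)$. Each cell lies in the union of a unit ball and of the thin components meeting this ball, so its $\ell$-neighborhood has bounded area. The adjacency graph of the cells embeds in $Y$.

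A graph with $k$ vertices on a surface of genus $q$ becomes planar after removing $O(\sqrt{qk})$ vertices \cite{DV}. A planar graph with at most $k$ vertices falls into components with at most $N$ vertices after removing $O(k/\sqrt N)$ vertices \cite{LT}. Take as pieces the unions of the cells in each component, and the removed cells. A step which leaves its piece starts almost surely within distance $\ell$ of a removed cell, and these points have area $O(\chi/\sqrt N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The following operations do not change $\fg$ and $\varphi:\sH\to\sX$. If $\BU$ is defined over $\Q$, we pass to its orthogonal complement. Next we replace $\sA$ by $(\sA\times\sA^\vee)^4$, which is principally polarized by Zarhin's trick. This multiplies $g$ and $\delta$ by $8$. Finally we pass to the covering of $U$ on which $\rho$ is trivial modulo $3$. Its degree is bounded, it does not change $\delta/\chi$, and a division into pieces as in \ref{ass}, c), pulls back to such a division. Now \ref{ass}, a), holds. Below $q$, $\chi$ and $\delta$ refer to the original family.

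Let $f$ not be of Shimura type. By \ref{type} the conclusion of \ref{criterion} fails. If $q\leq\chi/N_0$, we use \ref{pieces} and \ref{criterion} with $N=N_0$, and we obtain $8\delta>N_0^{-A}\chi$. This proves b), and a) in this case.

Let $q>\chi/N_0$. If $\chi\geq N_0$, we use \ref{criterion} with $N=\chi$ and with one piece, and we obtain $8\delta>\chi^{1/13}$. If $\chi<N_0$, we use that the integer $\delta$ is not zero. In both cases
$$\delta\gg\chi^{1/13}\geq\chi\cdot(N_0q)^{-12/13}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{abc}]
The local monodromies of the two Legendre families over $U$ are unipotent up to sign. After a quadratic twist, unramified over $U$, each family has at most one point with the wrong sign. So both become semi-stable on a covering of $Y$ of degree at most $4$, branched in at most four points of $S$. Its genus is $O(q+1)$. The degrees of the two Hodge bundles are $\deg(u)/2$ and $\deg(v)/2$, multiplied by the degree of the covering.

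Apply \ref{main} to the product of the two families. If it is of Shimura type, it comes from a family with singular fibres and without unitary part which reaches the Arakelov bound. By \cite{VZ}, Theorem 0.2, the generic fibre is then geometrically isogenous to the square of an elliptic curve.
\end{proof}

\begin{remark}
Corollary \ref{abc} fails in odd characteristic. Let $r\geq5$ be an odd prime power such that $r-1$ is not a square. On $Y=\BP^1$ take $u=x^{r-1}$, $v=(x+1)^{r-1}$ and $S=\BP^1(\F_r)$. Then $\deg(u)+\deg(v)=2(\#S-2)$. The ratio of the valuations of the two Tate parameters is $r-1$ at $x=0$ and $1$ at $x=1$. For isogenous curves both ratios would equal the degree of the isogeny up to squares.
\end{remark}

\end{document}
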